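# Algebraically integrable bodies without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold asked whether there are smooth closed hypersurfaces, other than ellipsoids in odd-dimensional spaces, for which the volume cut off by a hyperplane is an algebraic function of the hyperplane. We prove that they exist exactly in $\mathbb R^5,\mathbb R^7,\mathbb R^9,\dots$, and that Vassiliev's conjectured examples are among them. We give necessary and sufficient conditions for algebraic integrability in every odd dimension. In $\mathbb R^5$ we find all solutions: they are the ellipsoids and the projective images of the Dupin cyclides $S^2\times S^2$. In every odd dimension we find all solutions of Euler characteristic at most 4.

## 1. Introduction

A *body* is a compact $n$-dimensional $C^\infty$ submanifold with boundary $K\subset\mathbb R^n$. For $\xi\ne0$ put
$$V(\xi,t)=\operatorname{vol}\big(K\cap\{\xi\cdot x\le t\}\big),\qquad A=\partial_tV .$$
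The body, or its boundary, is *(algebraically) integrable* if $\Phi(\xi,t,V(\xi,t))\equiv0$ for some nonzero polynomial $\Phi$. Archimedes showed that balls in $\mathbb R^3$ are integrable, and Newton showed that smooth plane ovals are not. Arnold asked whether there are integrable hypersurfaces other than ellipsoids in odd-dimensional spaces [5, Problem 1987-14], and whether there are convex ones [5, Problem 1990-27].

### Previous results

- There are no integrable bodies for even $n$ (Vassiliev [16]).
- For odd $n$, only ellipsoids have $A$ polynomial in $t$ (Koldobsky–Merkurjev–Yaskin [13], Agranovsky [1]). Agranovsky, Koldobsky, Ryabogin and Yaskin [4] proved an even-dimensional analog.
- Every *convex* integrable body is an ellipsoid (Shan [14], October 2026). This settles Problem 1990-27.
- Without convexity, necessary conditions were known. For example, the second fundamental form must have even inertia indices [15], [3]. Vassiliev [17] showed that tubes around even-dimensional spheres in odd-dimensional spaces have finitely branched volume functions. He conjectured that they are integrable.

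To my knowledge, no connected smooth hypersurface other than an ellipsoid had been proved integrable.

### New results

From now on $n=2k+1\ge3$. We identify $(\xi,t)$ with the affine function $\eta(x)=t-\xi\cdot x$. The Fantappiè transform of $K$ is
$$\varphi(\eta)=\int_K\eta(x)^{-n-1}\,dx,$$
defined initially near $\eta=1$. *Archimedean points* are defined in §2 by explicit differential equations.

**Theorem A (criterion).** For a body $K\subset\mathbb R^n$ the following are equivalent.

- (a) $K$ is integrable.
- (b) For almost every $\xi$, the function $A(\xi,\cdot)$ is piecewise polynomial, with finitely many pieces.
- (c) $\varphi$ is a rational function.
- (d) $\partial K$ is real analytic, and each of its components contains a nonempty open set of Archimedean points.

Consequently, $K$ is integrable if and only if each component of $\partial K$ is. Integrability is preserved by projective transformations that keep $K$ bounded.

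An *even cyclide* is the image in $\mathbb R^n$ of $S^p(r)\times S^q(\sqrt{1-r^2})\subset S^n$ under stereographic projection from a point not on it. Here $p,q\ge2$ are even and $p+q=n-1$. These hypersurfaces are ring cyclides of Dupin [9].

**Theorem B (existence).** Let $M\subset\mathbb R^{2k+1}$ be a smooth, compact, connected, semialgebraic hypersurface. If its complex Zariski closure contains a complex $k$-plane through a general point, then $M$ is integrable. In particular, the following are integrable:

- all even cyclides, and Vassiliev's tubes;
- suitable hypersurface embeddings of every product of even-dimensional spheres;
- suitable embeddings of the flag manifolds $SU(3)/T\subset\mathbb R^7$, $SO(5)/T\subset\mathbb R^9$ and $G_2/T\subset\mathbb R^{13}$.

**Theorem C (classification).** Let $M\subset\mathbb R^n$ be a connected integrable hypersurface. Then $\chi(M)$ is positive and even. Moreover:

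1. If $\chi(M)=2$, then $M$ is an ellipsoid.
2. If $\chi(M)=4$, then $M$ is a projective image of an even cyclide.
3. If $n=3$, then $\chi(M)=2$. If $n=5$, then $\chi(M)\le4$.

Together with [16], this answers Problem 1987-14 in every dimension $n\ge2$. A body in $\mathbb R^3$ is integrable if and only if it is bounded by ellipsoids. **A body in $\mathbb R^5$ is integrable if and only if each boundary component is an ellipsoid or a projective image of a cyclide $S^2\times S^2$.** Part 1 extends Shan's theorem from convex bodies to all bodies with $\chi(K)=1$. For $n\ge7$ and $\chi(M)\ge6$ we have the criterion and examples, but no complete list.

The first half of the proof of Proposition 3.2 is Shan's semisimplicity argument [14], which builds on Vassiliev's monodromy method. We also use Kuiper's top sets (see [9]) and a formula of Herglotz–Petrovsky type (see [6]).

**Conventions.** "General" means outside a proper algebraic subset. A point of a hypersurface is *nondegenerate* if the second fundamental form is nondegenerate there. A direction $\xi$ is *good* if $\xi\cdot x$ is a Morse function on $\partial K$ with distinct critical values. The gradient of a nondegenerate critical value with respect to $\xi$ is the critical point. Together with Sard's theorem, this shows that good directions form an open set of full measure.

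## 2. Archimedean points

Let $x$ be a nondegenerate point of an analytic hypersurface, with tangent hyperplane $\xi\cdot x=h$. Let $\omega$ be a constant $2k$-form with $d(\xi\cdot x)\wedge\omega=dx$. On the complexified hypersurface choose Morse coordinates, so that $\xi\cdot x-h=\sum z_i^2$, and write $\omega=J(z)\,dz$. Let $\mathbb B\subset\mathbb R^{2k}$ be the unit ball and $\Delta=\sum\partial_{z_i}^2$. Termwise integration gives
$$B_x(t):=\int_{\sqrt{t-h}\,\mathbb B}\omega=\sum_{j\ge0}\frac{\pi^k\,\Delta^jJ(0)}{4^j\,j!\,(k+j)!}\,(t-h)^{k+j},\qquad J(0)\ne0. \tag{1}$$
By Stokes' theorem, $B_x(t)$ is the integral of a primitive of $\omega$ over the vanishing sphere $\sqrt{t-h}\,\partial\mathbb B$. This sphere lies in the hyperplane $\xi\cdot x=t$, where $\omega$ is canonical. So $B_x$ is independent of the choices, up to sign.

We call $x$ **Archimedean** if $B_x$ is a polynomial of degree at most $n-1$, that is, if
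$$\Delta^jJ(0)=0\quad\text{for all }j>k .$$

For a graph $x_n=u(x')$, the ratios $\Delta^jJ(0)/J(0)$ are stationary phase coefficients. They are polynomials in the derivatives of $u$ and in $1/\det u''$ [12, Theorem 7.7.5]. Hence, if a connected analytic hypersurface contains a nonempty open set of Archimedean points, all its nondegenerate points are Archimedean.

**Lemma 2.1.** Let $\xi$ be good, and let $x\in\partial K$ be a critical point with value $h$ and index $\nu$. Near $h$, modulo smooth functions, $A(\xi,t)$ equals
$$b(t)(t-h)_+^k\quad(\nu\text{ even}),\qquad b(t)(t-h)^k\log|t-h|\quad(\nu\text{ odd}),$$
where $b$ is smooth and $b(h)\ne0$. If $\partial K$ is analytic, then $A$ is analytic at transversal hyperplanes. If in addition $\nu$ is even, then $A=A_0\pm B_x\mathbf 1_{t>h}$ with $A_0$ analytic near $h$.

*Proof.* By Stokes' theorem, $\pm\partial_tA$ is the push-forward of $\omega|_{\partial K}$ under $\xi\cdot x$. By stationary phase, $x$ contributes to its Fourier transform a nonzero constant times
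$$(\operatorname{sgn}\lambda)^\nu e^{i\lambda h}\lambda^{-k}\sum_j\frac{(i/4\lambda)^j}{j!}\Delta^jJ(0).$$
Inverting termwise gives the first assertion. It also shows that for even $\nu$ the jump of $A$ at $h$ has Taylor series $\pm B_x$.

Now let $\partial K$ be analytic. Push-forwards of analytic forms under proper analytic submersions are analytic. This also holds for manifolds with boundary, if the map is submersive on the boundary. So it remains to show that, for even $\nu$, the contribution of a small Morse ball is analytic up to $h$ from each side.

This is clear for $\nu=0,2k$. Otherwise use real Morse coordinates with $\xi\cdot x-h=r-s$, where $r=|z_+|^2$ and $s=|z_-|^2$. Average the density over rotations to an analytic function $\bar J(r,s)$. With $\tau=t-h$, the ball $r+s\le\varepsilon$ contributes a constant times
$$\int_{\max(0,-\tau)}^{(\varepsilon-\tau)/2}(s+\tau)^{k-\nu/2-1}s^{\nu/2-1}\bar J(s+\tau,s)\,ds .$$
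Both exponents are nonnegative integers, which proves the claim. ∎

## 3. Proof of Theorem A

**Lemma 3.1.** If $K$ is integrable, each component $M$ of $\partial K$ is analytic and is Zariski dense in an irreducible hypersurface $X\subset\mathbb{CP}^n$ defined over $\mathbb R$.

*Proof* (cf. [16]). The function $V$ is analytic off an algebraic hypersurface. By Lemma 2.1, this hypersurface contains the tangent hyperplanes at all nondegenerate points. By biduality, those points lie in an algebraic hypersurface too.

Write $M$ locally as the graph of $u$ over a ball, and put $\kappa=\det u''$. Where $\kappa\ne0$, it satisfies a fixed nontrivial polynomial equation $R(x',\kappa)=0$. Thus $\kappa R(x',\kappa)\equiv0$ on the ball. A $C^\infty$ function on a ball satisfying a nontrivial polynomial equation is semialgebraic, hence analytic [7, Proposition 8.1.8]. So $\kappa$ is analytic.

Being compact, $M$ has nondegenerate points, and they are therefore dense. Hence $M$ lies in an algebraic hypersurface, and $u$ is analytic by the same result. Irreducibility follows because $M$ is connected and analytic. ∎

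### Vanishing cycles

We recall standard facts [15]. Since $X$ has nondegenerate points, its dual $X^\vee$ is a hypersurface.

Take a projective resolution $\pi:Y\to X$ over $\mathbb R$ that is an isomorphism over the smooth affine part of the normalization. Choose it so that the preimage $Y_\infty$ of the hyperplane at infinity has simple normal crossings. Each point of $M$ determines a smooth branch of $X$. So $M$ lifts to the smooth locus of the normalization, and hence to $Y$.

Let $c=1$ or $2$, and let $\Lambda=\{\eta_1=\dots=\eta_c=0\}$ be a general linear subspace of codimension $c$. The varieties $S=\pi^{-1}(\Lambda)$ and $S^\circ=S\setminus Y_\infty$ are smooth of dimension $m=2k-c$, and they vary in locally trivial families. Let $\sigma$ be a polynomial primitive of the volume form $dx/(d\eta_1\cdots d\eta_c)$ on $\Lambda$. Each $z\in H_m(S^\circ;\mathbb Q)$ has a period $I_z=\int_z\sigma$, which is a multivalued holomorphic function of the $\eta_i$.

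The subspaces $\Lambda$ tangent to $X$ form an irreducible hypersurface. At a general point of it, transversality to $(Y,Y_\infty)$ fails only at the contact point, where $S$ has an ordinary double point. For $c=1$ this follows from biduality, since no proper subvariety of $X$ has dual $X^\vee$. For $c=2$, apply Bertini's theorem to hyperplanes through the contact point.

The resulting *vanishing cycles* $v\in H_m(S^\circ;\mathbb Z)$ form one monodromy orbit up to sign. The local monodromy on both $H_m(S^\circ)$ and $H_m(S)$ is
$$T_vz=z\pm\langle z,v\rangle v .$$
For even $m$ we have $T_vv=-v$. By Deligne's theorem [10, Théorème 4.2.6], the monodromy representation on $H_m(S;\mathbb Q)$ is semisimple, because the family of varieties $S$ is smooth and projective.

**Proposition 3.2.** (a) implies (d).

*Proof.* Take $c=1$ and a general point $x\in M$ with definite second fundamental form. As a hyperplane crosses the tangent position, $A$ changes by $\pm B_x=\pm I_v$. Since $A$ is algebraic on both sides, $I_v$ is a nonzero algebraic function.

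Here $m$ is odd, so $\langle v,v\rangle=0$. For any vanishing cycle $v'$, all the functions $I_{v'}+j\langle v',v\rangle I_v$ with $j\in\mathbb Z$ are branches of one algebraic function. Hence $\langle v',v\rangle=0$.

Let $W\subset H_m(S;\mathbb Q)$ be the span of the vanishing cycles, and let $W'$ be an invariant complement. For $z\in W'$ we have $\langle z,v\rangle v\in W\cap W'=0$. So $v$ is orthogonal to all of $H_m(S;\mathbb Q)$. By Poincaré duality, $v=0$ in that group.

It follows that the Leray tube over $v$ is zero in $H_{2k}(Y\setminus S;\mathbb Q)$. Leray's residue formula gives
$$\partial_tI_v=\pm\frac1{2\pi i}\int_{\rm tube}\frac{\omega}{\eta},\qquad\text{so}\qquad \partial_t^{\,n}I_v=\text{const}\int_{\rm tube}\frac{\omega}{\eta^{\,n}} .$$
The constant $(n-1)$-form $\omega$ has a pole of order $n$ along the hyperplane at infinity, and $\eta^{-n}$ vanishes there to order $n$. So $\omega/\eta^n$ is a holomorphic form of top degree on all of $Y\setminus S$, and is therefore closed. Hence $\partial_t^nI_v\equiv0$, and the points of $M$ near $x$ are Archimedean. ∎

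### The remaining implications

Assume (d), and let $\xi$ be good. For $t\ll0$ we have $A=0$. Suppose $A$ is a polynomial of degree at most $n-1$ just below a critical value. By Lemma 2.1 the index cannot be odd. So $A$ changes by $\pm B_x$ and is again such a polynomial, up to the next critical value. By induction, **all indices are even** and
$$A(\xi,t)=\sum_{h_j<t}\pm B_{x_j}(t), \tag{2}$$
where $x_j$ are the critical points and $h_j$ their values. This proves (b), with degrees at most $n-1$.

For $N\ge n$ put $\varphi_N=\int_K\eta^{-N-1}dx$. Integration by parts gives
$$\varphi_N(\xi,t)=\frac{(-1)^N}{N!}\Big\langle\partial_s^{N+1}V(\xi,s),\frac1{t-s}\Big\rangle. \tag{3}$$
The Cauchy transform of a compactly supported distribution is rational exactly when the support is finite. So $\varphi_N(\xi,\cdot)$ is rational exactly when $A(\xi,\cdot)$ is piecewise polynomial of degree less than $N$. In that case, away from the poles,
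$$V(\xi,t)=\sum_{h<t}\operatorname*{Res}_{s=h}\,(s-t)^N\varphi_N(\xi,s). \tag{4}$$
In particular, (c) implies (b).

Assume (b). Then for some $N$ the function $\varphi_N(\xi,\cdot)$ is rational, of bounded degree, for a set of $\xi$ that is not null. Write $\varphi_N=\sum_jm_j(\xi)t^{-N-1-j}$, where the $m_j$ are polynomials. All sufficiently large minors of the Hankel matrix $(m_{i+j})$ vanish on that set, hence identically. By Kronecker's criterion, $\varphi_N$ is rational in $(\xi,t)$. Formula (4) then expresses $V$ through finitely many algebraic functions, which proves (a). Under (d) we may take $N=n$, which proves (c).

Thus the four conditions are equivalent. Condition (d) concerns each component separately. If $g\in GL_{n+1}(\mathbb R)$ keeps $K$ bounded, a change of variables gives $\varphi_{gK}(\eta)=|\det g|\,\varphi_K(\eta\circ g)$. So (c) is projectively invariant. ∎

## 4. Proof of Theorem B

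By generic smoothness, the complexification has near a general point a biholomorphic parametrization
$$(b,s)\mapsto x(b)+\sum_{i=1}^ks_iv_i(b),\qquad (b,s)\in(\mathbb C^k\times\mathbb C^k,0).$$
That point is nondegenerate, because $M$ is compact. Let $\xi\cdot x=h$ be its tangent hyperplane. Nondegeneracy implies that the functions $b_i'=\xi\cdot v_i(b)$ are coordinates in $b$ centered at $0$.

Write $\xi\cdot x(b)-h=\sum b_i'g_i(b')$ and put $s_i'=s_i+g_i(b')$. The height function becomes $h+\sum b'_is'_i$, so $\Delta=4\sum\partial_{b_i'}\partial_{s_i'}$. The parametrization is still affine in $s'$, so $J$ is a polynomial of degree at most $k$ in $s'$. Hence $\Delta^jJ=0$ for $j>k$, and Theorem A(d) applies.

For the examples, call a semialgebraic submanifold of dimension $2j$, in any codimension, *half-ruled* if its complexification contains a $j$-plane through a general point. Even-dimensional spheres are half-ruled. The property passes to products and to embedded images under central projection. So even cyclides are half-ruled.

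*Rotation.* Let $M\subset\{x_1>0\}\subset\mathbb R^{2k+1}$ be a half-ruled hypersurface. Then
$$\{(y,x_2,\dots,x_n):\ y\in\mathbb R^{2j+1},\ (|y|,x_2,\dots,x_n)\in M\}\cong M\times S^{2j}$$
is half-ruled. Indeed, the complex cone $x_1^2=y\cdot y$ is covered by linear spaces of dimension $j+1$. The fiber product over $x_1$ of such a space with a $k$-plane is a $(k+j)$-plane. Rotating a sphere once gives Vassiliev's tubes. Iterating gives all products of even-dimensional spheres.

*Adjoint orbits.* A regular adjoint orbit $G/T$ of a compact semisimple group is half-ruled. Its complexification contains $x+\mathfrak n$, where $x$ is a regular element of the Cartan subalgebra and $\mathfrak n$ is the sum of the positive root spaces. In rank two the orbit is a hypersurface in a sphere, and stereographic projection gives the last three examples. (They are suggested by the exact stationary phase formulas of Harish-Chandra and Duistermaat–Heckman.) ∎

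**Remark.** Agranovsky [2] conjectured that a strictly convex piece of hypersurface with polynomial section function is a quadric. This fails in every odd dimension. Near the origin, take
$$x_n=x_1^2+(x_2-x_1^2)^2+x_3^2+\dots+x_{n-1}^2 .$$
The volume-preserving substitution $x_2\mapsto x_2+x_1^2$ turns the projections of its small sections into ellipsoids, so $A=c(\xi)(t-h)^k$.

## 5. Geometry of an integrable hypersurface

From now on $M=\partial K$ is connected and integrable, and $\beta=\chi(M)$. Being compact and analytic, $M$ contains no line segment.

A *top set* is the set $F_1$ of maximum points of a nonzero linear function on $M$, or the set of maximum points of a second linear function on $F_1$.

**Proposition 5.1.**

1. Every Morse height function $\xi\cdot x$ on $M$ has exactly $\beta$ critical points, all of even index. The homology of its sublevel and superlevel sets injects into that of $M$, and $H_{\rm odd}(M)=0$. The outer normal points along $\xi$ at exactly $\beta/2=\chi(K)$ critical points.
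2. $X^\vee$ is defined by a real irreducible form $P$ of degree $\beta$, with $P(\xi,t)=\prod_j(t-h_j)$ for good $\xi$. The real points of $X^\vee$ are exactly the tangent hyperplanes of $M$.
3. A general real point of $X$ lies on $M$.
4. The discriminant of the second fundamental form of $X^\vee$ is a nonzero square in the function field $\mathbb C(X^\vee)$.
5. For a top set $F$, the map $H_*(F;\mathbb Z_2)\to H_*(M;\mathbb Z_2)$ is injective. Moreover, $F$ is connected and has even dimension.

The discriminant in (4) is well defined modulo squares because $\dim X^\vee$ is even.

*Proof.* (1) Evenness of the indices was proved with (2) in §3. The homological statements follow by Morse theory. The Gauss map has degree $\chi(K)=\beta/2$, and all its local degrees at regular points are $+1$.

(2) Write $\varphi=Q/R$ in lowest terms. Since $\varphi$ is homogeneous and holomorphic near $\eta=1$, we may take $R$ homogeneous and monic in $t$. By formulas (1)–(3), $\varphi(\xi,\cdot)$ has a pole of order exactly $k+1$ at each $h_j$ and no other poles. Hence $R=P^{k+1}$ with $P$ as stated. Its zero set is the Zariski closure of the set of tangent hyperplanes of $M$, which is $X^\vee$. The last assertion follows from continuity of roots and density of nondegenerate points.

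(3) The tangent hyperplane at a general real point of $X$ is real and has a unique contact point. By (2), that contact point lies on $M$.

(4) The leading polar coefficient of $\varphi$ at $h_j$ is a constant times $J(0)$. It also equals $Q/(\partial_tP)^{k+1}$, which is rational on $X^\vee$. In the chart $\xi_n=1$, write $M$ locally as $x_n=u(x')$ and $X^\vee$ as $t=h(\xi')$. Then $h''=-(u'')^{-1}$, so $\det h''=\text{const}\cdot J(0)^2$.

(5) Let $\xi_1,\xi_2$ be the linear functions defining $F$, and let $U$ be a neighborhood of $F$ in $M$ that retracts onto $F$. For small $s>0$, a Morse height function close enough to $\xi_1+s\xi_2$ has a superlevel set between $F$ and $U$. So (1) gives injectivity, and hence connectedness. A compact analytic set of dimension $d$ has $H_d(\,\cdot\,;\mathbb Z_2)\ne0$ [8]. Thus $\dim F$ is even. ∎

By (1), $\beta$ is positive and even. If $\beta=2$, then $X^\vee$ and $X$ are quadrics, so $M$ is an ellipsoid. If $n=3$, then $H_1(M)=0$ forces $\beta=2$. It remains to treat $\beta=4$ and $n=5$.

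## 6. Euler characteristic four

Assume $\beta=4$, so that $n\ge5$. Let $t_1\ge t_2\ge t_3\ge t_4$ be the roots of $P(\xi,\cdot)$. Then $t_1$ is the support function of $M$.

For good $\xi$, call $t_j$ *positive* if the outer normal at the critical point $\nabla t_j$ points along $\xi$, and *negative* otherwise. The root $t_1$ is positive, $t_4$ is negative, and exactly one of $t_2,t_3$ is positive.

Negative critical points cannot converge to a maximum point. So $t_1>t_3$ for all $\xi\ne0$, and likewise $t_2>t_4$. Thus every multiple root is double. Nearby it splits as $m\pm\sqrt\psi$, with $m$ and $\psi$ analytic and $\psi\ge0$. In particular, it gives a singular point of $X^\vee$.

### Step 1. A family of double points

Let $\Sigma=\{\xi\in S^{n-1}:t_1=t_2\}$. Take $\xi_0\in\Sigma$, with top set $F$. Let $\psi_2$ be the quadratic part of $\psi$ at $\xi_0$, and let $r$ be its rank.

The support function of $\operatorname{conv}F$ is the directional derivative of $t_1$ at $\xi_0$, namely $dm+\sqrt{\psi_2}$. So $\operatorname{conv}F$ is a solid ellipsoid of dimension $r$.

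The set $F$ is not a point. Otherwise a nearby Morse height function would have a superlevel set with two critical points inside a small ball of $M$, contradicting Proposition 5.1(1). Since $F$ contains the boundary of the ellipsoid and no segment, $\dim F=r-1$. By Proposition 5.1(5), $r-1$ is even and at least 2.

Near $\xi_0$ we have $\Sigma\subset\{d\psi=0\}$, so $\Sigma$ has codimension at least $r\ge3$ there.

As $M$ is not convex, the faces $\operatorname{conv}F$ with $\xi_0\in\Sigma$ cover a nonempty open part of $\partial\operatorname{conv}M$. Stratify $\Sigma$ into semialgebraic manifolds on which $r$ is constant. Some stratum $\Gamma$ satisfies $\dim\Gamma+r\ge n-1$, and the codimension bound forces equality. Put $p=r-1$ and $q=n-1-p$. Both are even and at least 2.

Regard $\Gamma$ as a $(q-1)$-dimensional manifold of supporting hyperplanes. Along it, $X^\vee$ has double points whose tangent cones have rank $p+2$. Furthermore,
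$$\text{no line joining two distinct points of }\Gamma\text{ lies in }X^\vee. \tag{5}$$
Indeed, let $\eta,\eta'\ge0$ on $M$ define two distinct supporting hyperplanes. They have no common zero on the smooth hypersurface $M$. So $\eta+\eta'>0$ on $M$, and $P(\eta+\eta')\ne0$.

### Step 2. The middle roots cross

If $t_3<t<t_2$, the hyperplane $H=\{\xi\cdot x=t\}$ is transversal to $M$. For good $\xi$, the Euler characteristic of $K\cap\{\xi\cdot x\le t\}$ counts the negative roots below $t$. That of the other half counts the positive roots above $t$. Since $\chi(K)=2$, we get $\chi(K\cap H)=2$ if $t_2$ is positive, and $\chi(K\cap H)=0$ otherwise.

This splits $\{t_2>t_3\}$ into two open sets $\Omega_2$ and $\Omega_0$, each invariant under $\xi\mapsto-\xi$. Good directions near $\Sigma$ lie in $\Omega_2$. We claim that $\Omega_0$ is also nonempty.

Suppose it is empty. We first show that $t_2>t_3$ everywhere. If $t_2=t_3$ at $\xi_0$, write $t_{2,3}=m\pm\sqrt\psi$. The leading form of $\psi$ at $\xi_0$ has even degree. Choose a vector $w$ on which it is positive. Then $\nabla\sqrt\psi(\xi_0+sw)$ has opposite limits, possibly zero, as $s\to0^+$ and $s\to0^-$. Hence
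$$\lim_{s\to0^+}\nabla t_2(\xi_0+sw)=\lim_{s\to0^-}\nabla t_3(\xi_0+sw).$$
The outer normal at this point of $M$ would be both $\xi_0$ and $-\xi_0$, which is impossible.

So the hyperplanes $H_\xi=\{\xi\cdot x=(t_2+t_3)/2\}$ are all transversal to $M$, and the manifolds $M_\xi=M\cap H_\xi$ form a bundle over $S^{2k}$. The fiber is connected by Mayer–Vietoris, since both halves of $M$ are connected and $H_1(M)=0$. The fiberwise Gauss map sends this bundle to the unit tangent bundle of $S^{2k}$, with degree $\chi(K\cap H_\xi)=2$ on fibers.

The Euler class of $S^{2k}$ is nonzero. By naturality, the derivation of $H^*(M_\xi;\mathbb Q)$ in the Wang sequence is therefore nonzero on the top class. This derivation has degree $1-2k$, so it vanishes on all lower classes. Hence the top class is not a product of lower classes. By Poincaré duality, $M_\xi$ is a rational homology sphere. Alexander duality then gives $\chi(K\cap H_\xi)=1$, a contradiction.

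### Step 3. The equation of $X^\vee$

Let $D$ be the union of the $(n-2)$-dimensional components of $\operatorname{Sing}X^\vee$. Take a general real projective line of directions $\xi$ that meets both $\Omega_2$ and $\Omega_0$. It avoids $\Sigma$. By Bertini's theorem, the part of $X^\vee$ over it is an irreducible plane quartic with exactly $\deg D$ singular points.

The real line of directions is a circle, so it contains at least two points where $t_2=t_3$. Hence $\deg D\ge2$. On the other hand, $t_1$ traces a smooth oval disjoint from the real arcs traced by $t_2$. So the normalized quartic has disconnected real locus and is not rational. It therefore has at most two singular points, and $\deg D=2$.

If $D$ were not contained in a hyperplane, it would be a union of two linear spaces with four independent equations. Then $P$ would depend on only four variables, and $X$ would lie in a hyperplane. So $D=\{\ell=g=0\}$, with $\ell$ a real linear form and $g$ a real quadratic form.

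Since $P$ is singular along $D$, we have $P\in(\ell,g)^2$. The coefficient of $g^2$ is nonzero because $P$ is irreducible. Completing the square gives
$$P=\text{const}\cdot(g^2-\ell^2g'),$$
with real quadratic forms $g,g'$. Thus $X^\vee$ is the projection of
$$Z^*=\{(\eta,\tau):\ g=\tau\ell,\ \ \tau^2=g'\}\subset\mathbb P^{n+1}$$
from the point $o$ with $\eta=0$, $\tau=1$. The projection is an isomorphism over $\ell\ne0$.

Along $\ell=0$ the quadratic part of $P$ has rank at most 2. So $\ell\neq0$ on $\Gamma$, and we may regard $\Gamma$ as a subset of $Z^*$.

### Step 4. The pencil of quadrics

We use the same letter for a quadratic form, its bilinear form and its matrix. The quadric $N_1=g-\tau\ell$ is smooth at each $z\in\Gamma$. So a unique form $N_z=\tau^2-g'+\lambda(z)N_1$ is singular at $z$, and its rank is at least $p+2$.

Let $z,z'\in\Gamma$ be distinct. Since $N_z(z,z')=0$, statement (5) forces $N_1(z,z')\neq0$. Since also $N_{z'}(z,z')=0$, we get $\lambda(z)=\lambda(z')$. Thus $N_z=N_0$ is independent of $z$.

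Now $\dim\ker N_0\le q+1$, and the $(q-1)$-manifold $\Gamma$ lies in the zero set of the nonzero form $c=N_1|_{\ker N_0}$. So $\dim\ker N_0=q+1$, and $\Gamma$ contains an open piece of the real quadric $c=0$. By (5) that quadric is not a cone, so $c$ is nondegenerate. In suitable real coordinates $z=(y,\theta)\in\mathbb R^{p+2}\oplus\mathbb R^{q+1}$,
$$N_0=a(y),\qquad N_1=c(\theta)-b(y),$$
with $a$ and $c$ nondegenerate. Write $o=(y_0,\theta_0)$. We have $\theta_0\ne0$, because $N_1(o,z)=-\ell/2\neq0$ on $\Gamma$.

**Claim.** We have $y_0\ne0$, and $b=\mu a\pm e^2$ for some $\mu\in\mathbb R$ and some nonzero real linear form $e$.

Let $z\in Z^*$ be general. Put
$$\alpha=N_1(o,z),\qquad\gamma=-N_0(o,z)=-a(y_0,y),\qquad N=\alpha N_0+\gamma N_1 .$$
Then $N(z,o)=0$, so $N(z,\cdot)=0$ is the pull-back of the tangent hyperplane of $X^\vee$. Differentiate $N=0$ twice along curves in $Z^*$. This shows that the second fundamental form of $X^\vee$ is, up to scale, the form $N$ on $T/z$, where
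$$T=\{N_0(z,\cdot)=N_1(z,\cdot)=0\}.$$
This form is nondegenerate. If $y_0=0$, its rank would be at most $p$. So $y_0\ne0$, and $N=(\alpha a-\gamma b)\oplus\gamma c$ is invertible for general $z$ near $\Gamma$.

Put $w=N^{-1}N_0z$. Then $T$ is the $N$-orthogonal complement of $z$ and $w$, and $N(z,z)=N(z,w)=0$. The vectors $z,w$ are independent, since $w$ has no $\theta$-component. Nondegeneracy on $T/z$ therefore means $N(w,w)\neq0$, which excludes $b\in\mathbb Ra$. Modulo squares, the discriminant is
$$f=\det N\cdot N(w,w)=\gamma^{q+1}\det c\cdot\operatorname{adj}(\alpha a-\gamma b)(ay,ay).$$
Expanding in $y$ and using $a(y)=0$, we get
$$f=\det a\,\det c\cdot\gamma^{q+2}\big(c(\theta_0,\theta)^p\,b(y)+O(|y|^3)\big).$$

By Proposition 5.1(4), $f$ is a square in the fraction field of $\mathbb C[y,\theta]/(N_0,N_1)$. The associated graded ring for the $(y)$-adic filtration is the domain $\mathbb C[y,\theta]/(a,c)$. So the initial form of $f$ is a square in the fraction field of that domain.

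As $p$ and $q$ are even, $b$ is a square there too. Specializing $\theta$ and using normality of the cone $a=0$, we get $b=\mu a+e^2$ over $\mathbb C$, with $e$ linear and nonzero. Since $\operatorname{rank}a\ge4$, comparison with the conjugate identity shows that $\mu$ and $e^2$ are real. This proves the claim.

### Step 5. Dualizing

Put $y'=(\theta,s)$ and $a'(y')=c(\theta)\mp s^2$. Identify $\mathbb R^{n+2}$ with the kernel $E$ of the linear form $\epsilon=s-e(y)$ on $\mathbb R^{p+2}\oplus\mathbb R^{q+2}$. Then $Z^*=\{a(y)=a'(y')=0\}\cap E$. Also $o=(y_0,y_0')$, with both components nonzero.

In the dual space consider
$$Z=\{(x,x'):\ a^{-1}(x)=0,\ \ a'^{-1}(x')=0,\ \ \langle x,y_0\rangle+\langle x',y_0'\rangle=0\}\subset\mathbb P(o^\perp)=\mathbb P^{n+1}.$$
This is a complete intersection of two quadrics. It is irreducible, since its dense part $\langle x,y_0\rangle\ne0$ is a product of two irreducible affine quadrics. It is singular where $x=0$ or $x'=0$, and at most along one further line. These sets have codimension at least 3, so $Z$ is normal.

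The original projective space is $\mathbb P((E/o)^*)=\mathbb P(o^\perp/\epsilon)$. A general point $N(z,\cdot)$ of $X$ is the restriction to $E$ of a covector $(\lambda ay,\lambda'a'y')\in Z$ that depends rationally on $z$. So projection from $\epsilon$ maps $Z$ birationally onto $X$.

By Proposition 5.1(3), a general real line that misses $M$ has no real point on $X$. So $\deg X$ is even. It is not 2, since $\deg X^\vee=4$. Hence $\deg X=4$ and $\epsilon\notin Z$. The projection is then finite, so $Z$ is the normalization of $X$.

Thus $M$ lifts to a compact subset of the smooth locus of $Z$. By Proposition 5.1(3), the lift contains every general real point of $Z$. It therefore equals the closure of the set of smooth real points. In particular, both forms $a^{-1}$ and $a'^{-1}$ are indefinite, and no singular point of $Z$ is a limit of smooth real points.

Suppose a real $x\ne0$ satisfied $a^{-1}(x)=\langle x,y_0\rangle=0$. Choose real null vectors $x_i\to x$ with $\langle x_i,y_0\rangle\ne0$, and a real null vector $x'$ with $\langle x',y_0'\rangle=-1$. The smooth points $(x_i,\langle x_i,y_0\rangle x')$ would converge to the singular point $(x,0)$, which is impossible.

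So $a^{-1}$ is definite on $y_0^\perp$, and likewise $a'^{-1}$ is definite on $y_0'^\perp$. In suitable real coordinates,
$$Z=\{|u|^2=|v|^2=w^2\},\qquad Z(\mathbb R)=S^p\times S^q .$$
Projection from $\epsilon=(u_0,v_0,w_0)$ embeds $S^p\times S^q$ with image $M$.

### Step 6. The projection is stereographic

Let $G=\lambda(|u|^2-w^2)+\mu(|v|^2-w^2)$ be the real quadric of the pencil that passes through $\epsilon$. Suppose $G(\epsilon,z)=0$ for a real $z\in Z$. Then the line $\epsilon z$ lies in $G=0$, so it is a secant or a tangent of $S^p\times S^q$. This is impossible for an embedding. Therefore
$$|\lambda||u_0|+|\mu||v_0|<|(\lambda+\mu)w_0| .$$
Square this and use $G(\epsilon)=0$ to get
$$2|\lambda\mu|\,|u_0||v_0|<\lambda\mu\,(|u_0|^2+|v_0|^2).$$
Hence $\lambda\mu>0$. After rescaling $u$ and $v$, the quadric $G=0$ is a round sphere containing $S^p\times S^q$ and $\epsilon$. Projection from $\epsilon$ is stereographic projection followed by a projective transformation. This proves Theorem C(2). ∎

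## 7. Dimension five

Let $n=5$ and $\beta>2$. We prove that $\beta=4$ by a parity argument on three-dimensional slices.

We use the notation of §3 with $c=2$. So $\Lambda=\{\eta_1=\eta_2=0\}$ is a 3-plane and $S$ is a complex surface. For general $\eta_1,\eta_2$, let $\tau_1,\dots,\tau_\beta$ be the roots of $P(\eta_1+\tau\eta_2)$. They correspond to the tangent hyperplanes that contain $\Lambda$. Put
$$r_j=\operatorname*{Res}_{\tau=\tau_j}\varphi(\eta_1+\tau\eta_2).$$
Let $\partial$ denote differentiation with respect to the constant term of $\eta_1$.

By biduality, $\Lambda$ becomes tangent to $X$ exactly when the pencil becomes tangent to $X^\vee$. So each vanishing cycle comes with a pair of colliding roots. Since $X^\vee\times X^\vee$ is irreducible, monodromy is doubly transitive on the roots, and every pair occurs.

For general real $\Lambda$, apply the Poincaré–Hopf theorem to the circle-valued function $\arg(\eta_1+i\eta_2)$ on $M\setminus\Lambda$. All its indices are even, so
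$$\#\{j:\tau_j\in\mathbb R\}=\beta-\chi(M\cap\Lambda). \tag{6}$$

**Lemma 7.1.** If $v$ is a vanishing cycle for which $\tau_i$ and $\tau_j$ collide, then
$$\partial^4I_v=\pm\kappa\,(r_i-r_j)\not\equiv0,$$
where $\kappa=5!/(2\pi\sqrt{-1})$.

*Proof.* Let $\eta_1,\eta_2$ be real and general. Let $f(a,b)$ be the density of the push-forward of $\mathbf 1_K\,dx$ under $(\eta_1,\eta_2)$. It is continuous, compactly supported, and smooth near $0$. For nonreal $w$,
$$\int_{-R}^R(w+\tau b)^{-6}d\tau=\frac{(w-Rb)^{-5}-(w+Rb)^{-5}}{5b}.$$
Take $w=a\pm i\varepsilon$, integrate against $f$, substitute $b\mapsto b/R$, and let $R\to\infty$. Dominated convergence gives
$$\int_{\mathbb R}\varphi(\eta_1\pm i\varepsilon+\tau\eta_2)\,d\tau=\mp\frac{2\pi i}5\int f(a,0)(a\pm i\varepsilon)^{-5}da .$$
Each integral on the left is $\pi i$ times the sum of the residues in the upper half-plane minus the sum in the lower one. Add the two identities and let $\varepsilon\to0$. Each real root moves to opposite half-planes in the two identities, so its contributions cancel. We obtain
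$$\partial_a^4f(0,0)=\kappa\sum_{\tau_j\notin\mathbb R}\operatorname{sgn}(\operatorname{Im}\tau_j)\,r_j. \tag{7}$$

Now take a general supporting hyperplane, and a general 3-plane in it through the contact point. Pushed slightly outward, this plane misses $M$, so all roots are real by (6). Pushed inward by $\delta$, it cuts from $K$ a small ball bounded by the vanishing cycle $v$. By (6), exactly the two colliding roots are then nonreal.

Here $f(0,0)=\pm I_v$, so (7) is the required identity. Both sides are not identically zero, since $I_v$ is $\delta^{3/2}$ times a nonvanishing analytic function. Analytic continuation gives the identity for all vanishing cycles. ∎

**Lemma 7.2.** If $z$ is a rational combination of vanishing cycles and $\partial^4I_z\equiv0$, then $z=0$ in $H_2(S;\mathbb Q)$.

*Proof.* Such $z$ form a monodromy-invariant space. For any vanishing cycle $v$, this space contains $T_vz-z=\pm\langle z,v\rangle v$. By Lemma 7.1, $\langle z,v\rangle=0$.

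Let $W_0$ be the image of this space in the span $W\subset H_2(S;\mathbb Q)$ of the vanishing cycles. By semisimplicity there is an equivariant projection $W\to W_0$. Since $T_v$ fixes $W_0$ and $T_vv=-v$, the projection kills every $v$. Hence $W_0=0$. ∎

**Lemma 7.3 (parity).** Let a real 3-plane $\Lambda_0$ be transversal to $M$ except at one point, where $M\cap\Lambda_0$ has the Morse singularity $z_1^2-z_2^2-z_3^2=0$. Suppose $\Lambda_0$ lies in a hyperplane tangent to $M$ at a nondegenerate point outside $\Lambda_0$. Let $\Lambda$ be a nearby 3-plane for which the cone opens into a two-sheeted hyperboloid. Then both sheets lie in the same component of $M\cap\Lambda$.

*Proof.* The hypotheses and the truth of the conclusion are unchanged when $\Lambda_0$ is perturbed among tangent 3-planes. So we may assume that $\Lambda_0$ is general among these, and that $\Lambda$ is general. Then exactly two roots collide at $\Lambda_0$, and some other root $\tau_j$ is real.

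Locally $S$ is given by $z_1^2-z_2^2-z_3^2=\varepsilon>0$. The vanishing cycle $v$ is the sphere on which $z_1$ is real and $z_2,z_3$ are imaginary. Complex conjugation preserves $v$ and its orientation, so $I_v$ is real. Since $\kappa$ is imaginary, Lemma 7.1 shows that the colliding roots form a nonreal conjugate pair $\tau_i,\tau_{\bar\imath}$. Orient $v$ so that $\partial^4I_v=\kappa(r_i-r_{\bar\imath})$.

Choose a vanishing cycle $u$ with $\partial^4I_u=\kappa(r_i-r_j)$. Its conjugate $\bar u$ is also a vanishing cycle. Because $\tau_j$ is real, $\partial^4I_{\bar u}=-\kappa(r_{\bar\imath}-r_j)$. Lemma 7.2 now gives
$$v=u+\bar u\quad\text{in }H_2(S;\mathbb Q).$$

Let $C$ be a component of $M\cap\Lambda$. It is a closed surface in $\mathbb R^3$, hence orientable. Conjugation fixes $C$ pointwise and preserves the orientation of the complex surface $S$. So $\langle C,v\rangle=2\langle C,u\rangle$ is even. But $v$ meets $M\cap\Lambda$ transversally in exactly two points, one on each sheet. Hence no component contains just one of the sheets. ∎

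**Lemma 7.4.** Let $\Lambda$ be a real 3-plane transversal to $M$.

1. If $\chi(M\cap\Lambda)\ne\beta$, then every component of $M\cap\Lambda$ is zero in $H_2(M;\mathbb Z_2)$.
2. In all cases, the components span a subspace of $H_2(M;\mathbb Z_2)$ of dimension at most one.

*Proof.* We may assume that $\Lambda$ is general.

(1) By (6), $\Lambda$ lies in a real hyperplane $H$ tangent to $M$ at a single nondegenerate point $x_1\notin\Lambda$. Translate $\Lambda$ inside $H$, away from $x_1$, until it misses $M$. After a small perturbation inside $H$, the slice undergoes one Morse modification at a time. By Lemma 7.3, components never merge or split. So each initial component sweeps out a compact 3-manifold in $M$ whose whole boundary is that component.

(2) By (1), we may assume $\chi(M\cap\Lambda)=\beta$. Translate $\Lambda$ inside a general hyperplane to just past the first Morse modification. The Euler characteristic changes by $\pm2$, so all components of the new slice are null-homologous by (1). The modification involves at most two of the old components. Their sum is then null-homologous, and so is every other old component. ∎

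### End of the proof of Theorem C

Since $M$ is not convex, some supporting hyperplane meets it in a top set $F_1$ that is not a point. By Proposition 5.1(5), $\dim F_1=2$.

If $F_1$ spans the hyperplane, it cannot contain the three-dimensional boundary of $\operatorname{conv}F_1$. In that case it has a proper top set that is not a point. In either case we obtain a two-dimensional top set $F=M\cap\Lambda$, where $\Lambda$ is a 3-plane in a supporting hyperplane. Its mod 2 Betti numbers are $b_0=1$, $b_1=0$ and $b_2\ge1$.

Let $e$ be the inner unit normal of that hyperplane. For $x\in\Lambda$ near $F$, define the small analytic function $u(x)\ge0$ by $x+u(x)e\in M$. It vanishes exactly on $F$. For small $\varepsilon>0$, the set $E_\varepsilon=\{u\le\varepsilon\}$ is a compact 3-manifold, and $F\hookrightarrow E_\varepsilon$ is a homotopy equivalence [11].

The graph map $x\mapsto x+u(x)e$ sends $E_\varepsilon$ into $M$ and fixes $F$. It identifies $\partial E_\varepsilon$ with the transversal slice $M\cap(\Lambda+\varepsilon e)$.

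Since $E_\varepsilon\subset\mathbb R^3$, the map $H_2(\partial E_\varepsilon)\to H_2(E_\varepsilon)$ is onto. So the components of the slice span the image of $H_2(F;\mathbb Z_2)$ in $H_2(M;\mathbb Z_2)$. By Proposition 5.1(5), this image has dimension $b_2\ge1$.

Lemma 7.4(2) gives $b_2=1$, so $\chi(F)=2$. Lemma 7.4(1) then gives
$$\beta=\chi(\partial E_\varepsilon)=2\chi(E_\varepsilon)=2\chi(F)=4 .\qquad∎$$
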